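# All-pairs distances with additive error O(log log n) in O(n²) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dor, Halperin and Zwick (1996) showed how to approximate all distances in an undirected unweighted graph with additive error $2k$ in time $\tilde O(n^{2+\Theta(1/k)})$. Later work improved only the constant in $\Theta(1/k)$. We show that this dependence on $k$ is not inherent. We give deterministic algorithms with additive error $2k$ in time $O(n^{2+3^{-k/3}})$, and with additive error $O(\log\log n)$ in time $O(n^2)$. The second needs no matrix multiplication algorithm beyond Strassen's.

## 1. Introduction

Let $G$ be an undirected unweighted graph on $n$ vertices. The problem $+\beta$-APSP asks for estimates with $d(u,v)\le \hat d(u,v)\le d(u,v)+\beta$ for all pairs $u,v$. For $\beta\le1$ it is as hard as Boolean matrix multiplication [DHZ]. We study how quickly the running time approaches the output size $n^2$ as $\beta$ grows.

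### Previous results

Write $\omega(a,b,c)$ for the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix.

* Dor, Halperin and Zwick [DHZ] solve $+2k$-APSP in time $\tilde O(n^{2+1/(3k-1)})$ for $k\ge2$. In time $\tilde O(n^2)$ this gives error $O(\log n/\log\log n)$, usually quoted as $O(\log n)$. To our knowledge, no smaller additive error was known in that time.

* Saha and Ye [SY], and Jin, Kirkpatrick, Stawarz and Vassilevska Williams [JKSV], use fast matrix multiplication. As stated in [JKSV], their exponents $2+t$ for $k\ge 2$ solve, respectively,
$$1+2(k+1)t=\omega\big(1-(k-1)t,\ 1-(k+1)t,\ 1-(k-2)t\big),$$
$$1+(k+1)t=\omega\big(1-(k-1)t,\ 1-(k+1)t,\ kt\big).$$
Since $\omega(a,b,c)$ is at least the sum of any two arguments, these force $t\ge 1/(4k-1)$ and $t\ge1/(3k+1)$, however fast matrices can be multiplied.

* In 2026, OpenAI [OAI] proved $\omega\le 9/4$, and Uznański [Uzn] extended the bound to rectangular products. Saha, Xu and Ye [SXY] computed exact distances from $n^\sigma$ sources in randomized time $n^{\omega(\sigma,1,1)+o(1)}$. Inserting these results into [DHZ] gives exponent $2+\tau(k)$, where
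$$\tau(c)=\frac{1}{2\,(c+1+\sqrt{c+1})}.$$
We have not seen this combination stated, but we treat it as known.

For $k\ge3$, all of these exponents are at least $2+1/(4k)$.

Faster convergence was known for *multiplicative* error 2. In time $\tilde O(n^2)$, Gupta [Gup] obtains a 2-approximation for pairs at distance $\Omega(\log\log n)$. Gupta and Shandilya [GS] obtain one for pairs at distance above a constant.

### New results

**Theorem 1.** Let $2\le T\le n$. There are deterministic algorithms with additive error
$$O\Big(1+\log\frac{\log n}{\log T}\Big)$$
that estimate

1. all distances from any $n/T$ given sources, in time $O(n^2)$;
2. all pairwise distances, in time $O(n^2T)$.

In particular, **$+O(\log\log n)$-APSP can be solved in time $O(n^2)$.**

In time $\tilde O(n^2T)$, the error of [DHZ] is $O(\log n/\log T)$. So Theorem 1 is an exponential improvement along the whole trade-off. Part 1 gives constant error in quadratic time from $n^{1-\varepsilon}$ sources, for any fixed $\varepsilon>0$.

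**Theorem 2.** For every fixed $k\ge1$, $+2k$-APSP can be solved deterministically in time $O(n^{2+3^{-k/3}})$. For $k\le7$, it can be solved deterministically with the exponents in the last row below.

| error $2k$ | 2 | 4 | 6 | 8 | 10 | 12 | 14 |
|---|---|---|---|---|---|---|---|
| best listed in [JKSV] | 2.2255 | 2.1462 | 2.1026 | 2.0773 | | | |
| $2+\tau(k)$, randomized | 2.1465 | 2.1057 | 2.0834 | 2.0691 | 2.0592 | 2.0519 | 2.0462 |
| $2+1/(4k)$ | | | 2.0833 | 2.0625 | 2.0500 | 2.0416 | 2.0357 |
| **this paper** | 2.1465 | 2.1057 | **2.0691** | **2.0519** | **2.0350** | **2.0265** | **2.0180** |

Our exponent is below $2+1/(4k)$, and hence below all the earlier ones, for every $k\ge3$. For $8\le k\le10$ this follows from the last column, and for $k\ge11$ from $3^{k/3}>4k$.

For errors 2 and 4 we only match the randomized combination above, deterministically. We do not decide whether some constant error is achievable for all pairs in time $n^{2+o(1)}$.

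### The idea and its sources

We start from the key idea of [GS], which is to split according to the size of a *constant-radius neighbourhood* of the shortest path. If the neighbourhood is large, a very small set of centres comes within constant distance of the path. If it is small, one can work locally with clusters of bounded size. In [GS] the split is made once, at size $n^{0.875}$, and matrix multiplication handles the large case.

We make the split at every scale and use matrix multiplication in the *small* case. Suppose there are $n/K$ sources. Where neighbourhoods have fewer than $K^{1.05}$ vertices, the edges pack into small blocks of constant diameter. Strassen's algorithm moves all the searches through these blocks exactly, within quadratic total time. Where neighbourhoods are larger, a detour of length 4 reaches one of $O(n/K^{1.05})$ centres, and these become the next sources.

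Thus constant error raises $K$ to a power, whereas in [DHZ] it only multiplies $K$ by $T$.

The recursion on source sets comes from [DHZ], and doubly exponential scales appear in [Gup]. Matrix products on constant-diameter clusters are used in [JKSV]. Batching breadth-first search (BFS) layers over a low-diameter decomposition is used in [SXY].

## 2. Conventions

The graph $G=(V,E)$ has $n\ge2$ vertices and $m$ edges. Distances may be infinite. Logarithms are base 2, and we use a RAM with $\Theta(\log n)$-bit words.

An **$e$-table for $S\subseteq V$** is an array $\hat d:S\times V\to\mathbb N\cup\{\infty\}$ with $d\le\hat d\le d+e$.

Let $H$ be a graph with a labelling $\ell:V(H)\to\mathbb N\cup\{\infty\}$. To **propagate** $\ell$ in $H$ is to compute
$$\ell^*(v)=\min_w\big(\ell(w)+d_H(w,v)\big)\quad\text{for all }v.$$
If the finite labels are $O(|V(H)|)$, BFS with buckets does this in linear time.

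Let $M(N,a,b)\ge Na+Nb+ab$ bound the time for Boolean matrix products of shapes $N\times a\times b$ and $N\times b\times a$. Smaller matrices are padded with zeros.

## 3. Two decompositions

The first decomposition limits the depth of our searches. It is the ball-growing argument of Awerbuch [Awe].

**Lemma 3.** Let $Q\ge1$ be an integer, and put $L=2Q\log n+2$. In time $O(m+n)$ we can find subgraphs of $G$, called *pieces*, and a set $X\subseteq V$ such that:

1. Every edge lies in exactly one piece, and every vertex lies in at least one. The vertex counts of the pieces sum to at most $2n$.
2. $|X|\le n/Q$, and every vertex outside $X$ lies in exactly one piece.
3. Every piece comes with a spanning tree of diameter at most $L$.

*Proof.* Pick a vertex of the remaining graph, which is initially $G$. Let $U_i$ be its ball of radius $i$ in that graph. Take the least $i\ge0$ with $|U_{i+1}|\le(1+1/Q)|U_i|$. Then $(1+1/Q)^i\le n$, so $i\le Q\log n$.

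Create a piece with vertex set $U_{i+1}$ and all remaining edges that have an endpoint in $U_i$. Its BFS tree has diameter at most $2(i+1)\le L$. Add $U_{i+1}\setminus U_i$ to $X$, delete only $U_i$ from the remaining graph, and repeat.

The deleted sets partition $V$, so the boundary sets $U_{i+1}\setminus U_i$ have total size at most $n/Q$. A vertex that is never in a boundary set lies only in the piece that deletes it. An edge is assigned when the first of its endpoints is deleted. Each iteration scans only the adjacency lists of the vertices it deletes. ∎

For the rest of this section and the next, fix $r\in\{1,2,3\}$ and integers
$$1=b_0\le b_1\le\dots\le b_r.$$
Apply Lemma 3 with $Q=b_r$, and let $F$ be the *disjoint* union of the pieces. It has $m$ edges and at most $2n$ vertices, each a copy of a vertex of $G$.

The second decomposition separates large neighbourhoods from small ones. We build *clusters* in $F$ at levels $0,\dots,r$. The clusters of level $i$ are pairwise disjoint. Each has exactly $b_i$ vertices and a *centre*, which need not belong to it. Clusters of different levels may overlap.

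The level-0 clusters are the singletons, each its own centre. For $i=0,\dots,r-1$, process the level-$i$ clusters $A$ one at a time:

1. List the vertices that have a neighbour in $A$ and are not yet in a level-$(i+1)$ cluster.
2. While the list has at least $b_{i+1}$ vertices, remove $b_{i+1}$ of them to form a level-$(i+1)$ cluster with the same centre as $A$. For each removed vertex, record one *parent edge* joining it to $A$.
3. Let $B$ be the set left on the list, so that $|B|<b_{i+1}$. The *level-$i$ block* $(A,B)$ consists of all edges of $F$ between $A$ and $B$.

Let $E_0$ consist of the edges of the level-0 blocks, the parent edges, and the spanning trees of the pieces. Let $H$ be the spanning subgraph of $F$ formed by $E_0$ and all blocks. Let $Y$ be the set of centres of level-$r$ clusters.

The construction takes time $O(m+n)$, since each level scans each adjacency list at most once.

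**Lemma 4.**

1. $|E_0|=O(nb_1)$ and $|Y|\le2n/b_r$. There are at most $2n/b_i$ blocks of level $i$.
2. For each block $(A,B)$, any two vertices of $A\cup B$ are within distance $2r$ in $H$.
3. If an edge of $F$ is not in $H$, then *each* of its endpoints is within distance $r$ of $Y$ in $H$.

*Proof.* There are at most $2n/b_i$ clusters of level $i$. Each level-0 block has fewer than $b_1$ edges, and there are $O(n)$ parent and tree edges. This proves (1).

Parent edges connect each vertex of a level-$i$ cluster to its centre in at most $i$ steps. So for a level-$i$ block, all of $A\cup B$ is within distance $i+1\le r$ of the centre of $A$ in $H$. This proves (2).

For (3), let $V_i$ be the union of the level-$i$ clusters. It suffices to show that every edge $xy$ of $F$ with $\{x,y\}\not\subseteq V_r$ lies in $H$. Take the least $i\ge0$ with $\{x,y\}\not\subseteq V_{i+1}$. Then $i<r$ and $x,y\in V_i$. Say $y\notin V_{i+1}$, and let $A$ be the level-$i$ cluster containing $x$. When $A$ was processed, $y$ was listed and never removed. So $xy$ belongs to the block of $A$. ∎

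## 4. Reducing the number of sources

For $s\ge1$ and an integer batch size $N\ge1$, define
$$\Phi(s,N)=s\,n\,b_1+\sum_{i=1}^{r-1}\frac n{b_i}\Big(\frac sN+b_r\log n\Big)\,M(N,b_i,b_{i+1}).$$

**Lemma 5.** Any collection of at most $s$ labellings can be propagated in $H$, exactly, in total time $O(m+\Phi(s,N))$.

*Proof.* In this proof, "block" means a block of level at least 1. Build the $A\times B$ adjacency matrix of each block. For each vertex, list the blocks that contain it. This takes time $O(m+n+\sum_{i=1}^{r-1} nb_{i+1})$, which is within the bound.

The components of $H$ have the same vertex sets as the pieces, and we treat them separately. Consider a component with $n'$ vertices. Its diameter is at most $L'=\min(\lfloor L\rfloor,n'-1)$, because it contains the spanning tree of its piece.

Skip the labellings that are infinite on the whole component. From each other labelling subtract its minimum on the component, and add it back at the end. Now every $\ell^*$ takes values in $\{0,\dots,L'\}$.

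Let $R_\ell(j)=\{v:\ell^*(v)=j\}$. Then $R_\ell(0)=\ell^{-1}(0)$. The layer $R_\ell(j+1)$ consists of the vertices outside earlier layers that have label $j+1$ or have an $H$-neighbour in $R_\ell(j)$.

We compute the layers of all labellings together, in rounds $j=0,\dots,L'$. Round $j$ finds the neighbours of each $R_\ell(j)$ as follows.

*Edges of $E_0$.* Scan these edges directly from $R_\ell(j)$. Each vertex is in only one layer per labelling. Over all rounds, components and labellings, the cost is $O(snb_1)$. This also covers bucketing the labels and looping over the rounds, since $L'<n'$.

*Edges of a block $(A,B)$.* Call $\ell$ *active* for the block in round $j$ if $R_\ell(j)$ meets $A\cup B$. We find the active labellings by scanning the block lists of the vertices in the current layers. Over all rounds, this costs $O(s(|A|+|B|))$ per block.

Divide the active labellings into batches of size $N$, with at most one incomplete batch. For each batch, form the matrix whose rows are the indicator vectors of the sets $R_\ell(j)\cap A$. Its Boolean product with the block's adjacency matrix gives their neighbours in $B$. A second product handles the direction from $B$ to $A$.

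It remains to count batches. Since $|\ell^*(x)-\ell^*(y)|\le d_H(x,y)$, Lemma 4(2) shows that a labelling is active for a given block in at most $2r+1$ rounds. So the total number of batches for that block is at most
$$\frac{(2r+1)s}N+L'+1=O\Big(\frac sN+b_r\log n\Big).$$
A batch for a level-$i$ block costs $O(M(N,b_i,b_{i+1}))$. The resulting bound absorbs the cost of finding active labellings, since $M(N,a,b)\ge N(a+b)$. Summing over the blocks with Lemma 4(1) proves the lemma. ∎

**Proposition 6.** In time $O(m+n)$ we can find $Z\subseteq V$ with $|Z|\le 3n/b_r$ and the following property. Given an $e$-table for $Z$ and any $S\subseteq V$ with $|S|\le s$, we can compute an $(e+2r)$-table for $S$ in time $O(m+\Phi(s,N))$.

*Proof.* Let $Z$ consist of $X$ and the vertices of $G$ that have a copy in $Y$. Then $|Z|\le n/b_r+2n/b_r$.

Let $\hat d$ be the given table. For each $u\in S$, define a labelling $\ell_u$ of $H$:

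* Copies of $u$ get label 0.
* Copies of $z\in Z\setminus\{u\}$ get label $\hat d(z,u)$.
* All other vertices get label $\infty$.

Propagate these labellings by Lemma 5. As the estimate for $(u,v)$, output the least value of $\ell_u^*$ on a copy of $v$.

Every label is at least the true distance from $u$, and paths in $H$ project to walks in $G$. So the estimate is at least $d(u,v)$.

For the upper bound, let $P$ be a shortest path from $u$ to $v$. Let $x$ be its last vertex in $X\cup\{u\}$. Each later vertex lies in only one piece, so the suffix of $P$ from $x$ to $v$ lies within a single piece. Identify this suffix with its copy in $F$. Note that $\ell_u(x)\le d(u,x)+e$.

If all edges of the suffix are in $H$, then
$$\ell_u^*(v)\le d(u,x)+e+d(x,v)=d(u,v)+e.$$

Otherwise, take the last edge of the suffix that is not in $H$, and let $y$ be its endpoint nearer to $v$. By Lemma 4(3), some $z\in Y$ has $d_H(z,y)\le r$. As $z$ is a copy of a vertex of $Z$, we have $\ell_u(z)\le d(u,y)+r+e$. The path from $y$ to $v$ lies in $H$, so
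$$\ell_u^*(v)\le \big(d(u,y)+r+e\big)+r+d(y,v)=d(u,v)+e+2r.\qquad∎$$

## 5. Proof of Theorem 1

The recursion ends with the following lemma. It adapts arguments of [DHZ] and Knudsen [Knu].

**Lemma 7.**

1. In time $O(n^2)$ we can find a spanning subgraph with $O(n^{5/3})$ edges in which every distance grows by at most 2.
2. A 4-table for any $S\subseteq V$ can be computed in time $O(n^2+|S|\,n^{4/3})$.

*Proof.* Initially all vertices are unmarked. In step $i=1,2,\dots$, choose a vertex $z_i$ with the most unmarked neighbours, and let $C_i$ be the set of these neighbours. If $|C_i|<n^{1/3}$, stop and set $p=i-1$. Otherwise mark $C_i$, and call the edges from $z_i$ to $C_i$ *star edges*. Then $p\le n^{2/3}$. By maintaining counters, the process takes time $O(n^2)$.

For $i\le p+1$, let $G_i$ consist of all star edges and all edges with an endpoint that is unmarked at the start of step $i$. By the choice of $z_i$, it has at most $n+n|C_i|$ edges. In particular, $G_{p+1}$ has $O(n^{4/3})$ edges.

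Bucket the edges by the last $G_i$ that contains them. Each $G_i$ can then be built in time linear in its size. For $i\le p$, run BFS from $z_i$ in $G_i$, obtaining distances $d_i(\cdot)$. The total time is $O(n^2)$, because the sets $C_i$ are disjoint.

Let $P$ be a shortest path from $u$ to $v$. If no vertex of $P$ is ever marked, then $P\subseteq G_{p+1}$. Otherwise let $i$ be least such that $P$ meets $C_i$. Then $P\subseteq G_i$, and a star edge joins $z_i$ to $P$. Hence $d_i(u)+d_i(v)\le d(u,v)+2$. So $G_{p+1}$ together with the $p$ BFS trees proves (1).

For (2), fix $u\in S$. Label $u$ with 0, label each $z_j\ne u$ with $\min_{h\le p}(d_h(u)+d_h(z_j))$ for $j\le p$, and label all other vertices with $\infty$. Propagate in $G_{p+1}$. This takes time $O(n^{4/3})$ and never underestimates a distance.

If $P$ has no marked vertex, the estimate for $v$ is exact. Otherwise let $y\in C_j$ be the last marked vertex of $P$. With $i$ as above, $d_i(u)+d_i(z_j)\le d(u,y)+3$. The edge $z_jy$ and the part of $P$ after $y$ lie in $G_{p+1}$. So the estimate is at most $d(u,v)+4$. ∎

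**Proof of Theorem 1.** Replace $G$ by the subgraph of Lemma 7(1). This adds 2 to the final error and ensures $m=O(n^{5/3})$.

We prove part 1 for any source set $S_0$ of size at most $3n/T$. Put $K_0=T$ and $K_{j+1}=K_j^{1.05}$. Let $J$ be the first index with $K_J\ge n^{1/3}$. Then
$$J=O\Big(1+\log\frac{\log n}{\log T}\Big).$$

For each $j<J$, write $K=K_j$ and apply Proposition 6 with
$$r=2,\quad b_1=\lceil K^{0.95}\rceil,\quad b_2=\lceil K^{1.05}\rceil,\quad N=\lceil K^{0.6}\rceil,\quad s=3n/K.$$
Let $S_{j+1}$ be the resulting set $Z$. Thus $|S_j|\le3n/K_j$ for all $j\le J$.

Since $|S_J|\le 3n^{2/3}$, Lemma 7(2) gives a 4-table for $S_J$ in time $O(n^2)$. Proposition 6 then gives tables for $S_{J-1},\dots,S_0$ in turn. The last is a $(4J+4)$-table.

To bound the time of step $j$, cut the matrices into $N\times N$ squares and use Strassen's algorithm [Str]. Since $N\le b_1\le b_2$ and $\log 7<3-\frac16$, we can take
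$$M(N,b_1,b_2)=O\big(Nb_1b_2\,N^{-1/6}\big)=O\big(Nb_1K^{0.95}\big).$$
Using $K<n^{1/3}$, we obtain
$$\Phi(s,N)=O\big(snK^{0.95}+nK^{2.6}\log n\big)=O\big(n^2K^{-0.05}+n^{28/15}\log n\big).$$
The first terms sum to $O(n^2)$, because
$$\sum_jK_j^{-0.05}\le\sum_{j\ge0}2^{-0.05\cdot1.05^j}=O(1).$$
The remaining terms, including $O(m)$ per step, sum to $o(n^2)$, because $J=O(\log\log n)$. This proves part 1.

For part 2, apply Proposition 6 with $r=1$, $b_1=\lceil T\rceil$ and $S=V$. Its set $Z$ has size at most $3n/T$, so the argument above supplies a table for $Z$. The additional step takes time $O(n^2T)$. The total error in the original graph is at most $4J+8$. ∎

## 6. Proof of Theorem 2

We use the following bounds. Recall that $\omega(a,b,c)$ is symmetric and homogeneous of degree one.

**Fact** ([Uzn], Theorem 1.1 and Corollary 1.2).

* (a) If $a\ge b\ge c\ge0$ and $c\le ab/(a+b)$, then $\omega(a,b,c)=a+b$.
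* (b) If $\sigma\ge\rho/2>0$, then $\omega(\sigma,\rho,\rho)\le2\rho+(2\sigma-\rho)^2/(4\sigma)$.

These bounds hold over $\mathbb Q$. After denominators are cleared, a fixed bilinear algorithm applied recursively to 0/1 matrices uses only $O(\log n)$-bit integers. So they apply to Boolean products in our model.

Below, $\hat O(f)$ means $O(fn^\varepsilon)$ for any desired fixed $\varepsilon>0$. By rounding the shape exponents up to a fine grid, we need only finitely many bilinear algorithms for each $\varepsilon$.

**Lemma 8.** Fix $t>0$, $\kappa\ge0$ and $r\in\{1,2,3\}$. Put $\kappa'=r(\kappa+t)$, and suppose $\kappa+r\kappa'\le1$. Then computing an $(e+2r)$-table for $O(n^{1-\kappa})$ sources reduces, in time $\hat O(n^{2+t})$, to computing an $e$-table for $O(n^{1-\kappa'})$ sources.

*Proof.* Put $\delta=\kappa+t$ and $\nu=r(r-1)\delta=(r-1)\kappa'$. Apply Proposition 6 with $b_i=\lceil n^{i\delta}\rceil$, $N=\lceil n^\nu\rceil$ and $s=\Theta(n^{1-\kappa})$.

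The hypothesis says $\kappa'+\nu\le1-\kappa$, so $b_r=O(s/N)$. For $1\le i<r$ we have $\nu\ge i(i+1)\delta\ge(i+1)\delta$, and therefore
$$\frac1{i\delta}\ge\frac1{(i+1)\delta}+\frac1\nu.$$
Fact (a) gives $M(N,b_i,b_{i+1})=\hat O(Nb_{i+1})$. Hence every term of $\Phi(s,N)$ is $\hat O(s\,n^{1+\delta})=\hat O(n^{2+t})$. ∎

For small $k$ we end the recursion with exact distances. With randomization, the next bound follows from [SXY] and the Fact. Lemma 3 gives a short deterministic version of their batching argument.

**Lemma 9.** Fix $\sigma\in(1/2,1]$, and put $g(\sigma)=(2\sigma-1)^2/(4\sigma)$. A 0-table for $O(n^\sigma)$ sources can be computed deterministically in time $\hat O(n^{2+g(\sigma)})$.

*Proof.* Apply Lemma 3 with $Q=1$. The pieces have sizes $n_a$ with $\sum_a n_a\le2n$, and diameter at most $L=O(\log n)$.

Run a BFS in $G$ from each source. To find its next layer, a search sends a *request* to each piece that meets its current layer, one request at a time. The request asks for the neighbours of the layer along the edges of that piece. A piece meets at most $L+1$ layers of any search. So writing requests and reading answers costs $O(nL)$ per search.

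We serve requests in phases. In each phase, $s$ is an upper bound on the number of unfinished searches. Initially it is the number of sources. Whenever at least $N_a=\lceil sn_a/(4n)\rceil$ requests are waiting at piece $a$, serve $N_a$ of them with one $N_a\times n_a\times n_a$ product.

If no piece can be served, the number of unfinished searches is at most $\sum_a(N_a-1)<s/2$. We then halve $s$ and start a new phase. There are $O(\log n)$ phases. In each one, piece $a$ is served at most $(L+1)s/N_a=O(Ln/n_a)$ times.

Write $n_a=n^{1-\eta}$, so that $N_a=O(n^{\max(\sigma-\eta,0)})$. We claim that one product costs $\hat O(n_a^2\,n^{g(\sigma)})$.

* If $\eta\ge2\sigma-1$, then $N_a=O(\sqrt{n_a})$, and Fact (a) gives cost $\hat O(n_a^2)$.
* Otherwise, Fact (b) gives cost $\hat O(n_a^2n^\gamma)$ with
$$\gamma=\frac{(2\sigma-1-\eta)^2}{4(\sigma-\eta)}\le g(\sigma).$$
The inequality holds because $\frac{2\sigma-1-\eta}{\sigma-\eta}\le\frac{2\sigma-1}{\sigma}$ when $\sigma\le1$.

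The total time is therefore $\hat O\big(\sum_a n\,n_a\,n^{g(\sigma)}\big)=\hat O(n^{2+g(\sigma)})$. ∎

**Proof of Theorem 2.** A *schedule* is a sequence $(r_1,\dots,r_p)$ with entries in $\{1,2,3\}$. Define $c_0=0$ and $c_j=r_j(c_{j-1}+1)$. The *load* of the schedule is $\max_j(c_{j-1}+r_jc_j)$.

Suppose the load is at most $1/t$. Then Lemma 8 applies at step $j$, with $\kappa=c_{j-1}t$ and $\kappa'=c_jt$. So in time $\hat O(n^{2+t})$, APSP with error $e+2\sum_jr_j$ reduces to computing an $e$-table for $O(n^{1-c_pt})$ sources.

*The table, $k\le7$.* Put $q=\sqrt{c_p+1}$ and $t=\tau(c_p)=1/(2q(q+1))$. Then
$$\sigma:=1-c_pt=\frac{q+1}{2q}\qquad\text{and}\qquad g(\sigma)=\frac1{2q(q+1)}=t.$$
So Lemma 9 supplies the last table, with $e=0$, in time $\hat O(n^{2+t})$. We use the following schedules.

| $k=\sum r_j$ | schedule | $c_p$ | load | $1/\tau(c_p)$ |
|---|---|---|---|---|
| 1 | (1) | 1 | 1 | 6.828… |
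| 2 | (2) | 2 | 4 | 9.464… |
| 3 | (1,2) | 4 | 9 | 14.472… |
| 4 | (2,2) | 6 | 14 | 19.291… |
| 5 | (1,2,2) | 10 | 24 | 28.633… |
| 6 | (2,2,2) | 14 | 34 | 37.745… |
| 7 | (1,2,2,2) | 22 | 54 | 55.591… |

In every row the load is less than $1/t$. Rounding $2+t$ up gives the exponents in Theorem 2. Each is smaller than $2+3^{-k/3}$.

*The general bound, $k\ge7$.* Let $a=\lfloor(k-7)/3\rfloor$. Take the schedule $(1,2,3,\dots,3,2)$ with $a$ threes. Then
$$c_{p-1}=\frac{11\cdot3^a-3}2,\qquad c_p=11\cdot3^a-1.$$
Put $t=1/(33\cdot3^a)$. Then $c_pt=\frac13-t$, and $c_jt<\frac16$ for $j<p$. So the load is less than $5/(6t)$.

The last source set has size $O(n^{2/3+t})$. Lemma 7(2) gives a 4-table for it in time $O(n^{2+t})$. The total error is
$$4+2(5+3a)=2(7+3a)\le2k.$$
Finally, $a\ge(k-9)/3$ gives $t\le\frac9{11}\,3^{-k/3}$. Hence the running time $\hat O(n^{2+t})$ is $O(n^{2+3^{-k/3}})$. ∎
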